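\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\car}{char}
\newcommand{\F}{\mathbb F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title{Counterexamples to the Donald--Flanigan conjecture\\ in every positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the group algebra of a finite group need not have a separable deformation, which disproves the Donald--Flanigan conjecture. We begin by finding generators of the second Hochschild cohomology group for groups of Heisenberg type. A formula for their circle products then gives all the formal deformations for a family of Frobenius groups. Finally, using comparison morphisms between the bar resolution and a product of periodic resolutions, we prove that for every prime $p$ the conjecture fails even for $p$-groups. Our smallest counterexamples are the two extraspecial groups of order $128$.
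\end{abstract}

\section{Introduction}

Let $G$ be a finite group and let $k$ be a field of characteristic $p>0$. By Maschke's theorem, the group algebra $kG$ is separable exactly when $p$ does not divide the order of $G$. A {\bf separable deformation} of $kG$ is a formal deformation over $k[[t]]$, in the sense of Gerstenhaber \cite{G}, which becomes separable over $k((t))$. The {\bf Donald--Flanigan conjecture}, which goes back to the paper \cite{DF} of 1974, asserts that such a deformation always exists, at least when $k$ is large enough.

Donald and Flanigan treated abelian groups. The conjecture was later established for groups with cyclic Sylow $p$-subgroups \cite{S}, for groups with a normal abelian Sylow $p$-subgroup \cite{GS}, for blocks with dihedral defect groups \cite{ES} and for most finite reflection groups \cite{GGS}. Gerstenhaber and Green \cite{GGr} showed that it implies $\HH^1(kG)\neq0$ whenever $p$ divides $|G|$, and this consequence was verified in \cite{FJL} by means of the classification of finite simple groups. The quaternion group of order $8$ was proposed as a counterexample in \cite{GGi}. However, Barnea and Ginosar \cite{BG} found a separable deformation of its group algebra, and Ginosar \cite{Gi} did the same for the generalized quaternion groups. To our knowledge no counterexample has been found since.

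To disprove the conjecture one has to control every deformation of some group algebra. This requires explicit generators of $\HH^2(kG)$, in a form in which their obstructions can be computed. Our computation resembles the one made by Redondo and Rom\'an \cite{RR} for the Gerstenhaber structure of quadratic string algebras. They split the Hochschild complex into small summands, and they treat the summands spanned by orbits of a cyclic group through the exact sequence formed by $1-\tau$ and the norm. Norms of orbits thus appear as generators. Comparison morphisms then take these generators to the bar resolution, where products are computed.

We work with $p$-groups $P$ of {\bf Heisenberg type} $(n,q)$, that is, central extensions of $\F_q^{2n}$ by $\F_q$ whose commutator is a symplectic form (Definition \ref{type}). The relevant orbits are the non-central conjugacy classes. We find that for $n\geq3$ their norms account for all the corresponding summands of $\HH^2(kP)$, see Theorem \ref{generators}, and that the resulting cocycles have zero circle products with each other. This leads to the following theorems.

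\medskip

{\bf Theorem} (Theorem \ref{frobenius}) {\it For every prime $p$ there is a Frobenius group $G$, with kernel a $p$-group of Heisenberg type, such that every deformation of $kG$ has a non-zero ideal of square zero. If $p\equiv1\pmod 3$, one can take $G$ of order $3p^7$.}

\medskip

{\bf Theorem} (Theorem \ref{extraspecial}) {\it Let $\car k=2$ and let $P$ be an extraspecial $2$-group of order at least $128$. In every deformation of $kP$, the commutator ideal is non-zero and has square zero.}

\medskip

{\bf Theorem} (Theorem \ref{pgroups}) {\it Let $P$ be of Heisenberg type $(n,p^f)$, with $n\geq2$ and $f\geq26$. In every deformation of $kP$, the commutator ideal is non-zero and nilpotent.}

\medskip

In all three cases $k$ is any field of the given characteristic, and no deformation becomes semisimple over $k((t))$. The first theorem has the shortest proof and already settles the conjecture. The underlying phenomenon is that a central commutator $z$ keeps satisfying $z^p=1$, exactly or up to a small error, when the algebra is deformed. This equation is separable in characteristic zero, which is why the semisimplicity of $\mathbb Q_pP$ causes no contradiction. In characteristic $p$ it makes $z-1$ nilpotent.

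Section 2 contains the background on deformations and on our groups. In Section 3 we compute the second Hochschild cohomology groups. In Section 4 we obtain the formulae for the circle products, use comparison morphisms to construct a homotopy on the bar complex, and prove the three theorems.

\section{Preliminaries}

\subsection{Formal deformations}

Throughout, $k$ is a field of characteristic $p>0$, $R=k[[t]]$ and $R_N=R/t^NR$. A {\bf deformation} of a finite dimensional $k$-algebra $A$ is an associative $R$-bilinear product on $\Lambda=A[[t]]$ which reduces modulo $t$ to the product of $A$. As usual, we may assume that the unit is unchanged, and we use normalized cochains only. We put $\Lambda_N=\Lambda/t^N\Lambda$. Deformations over $R_N$ are defined in the same way.

If $\Lambda$ has a non-zero nilpotent ideal, then so does $\Lambda\otimes_Rk((t))$, and the deformation is not separable. The {\bf commutator ideal} of $\Lambda$ is the two-sided ideal generated by the elements $[a,b]=ab-ba$. For units we write $(a,b)=aba^{-1}b^{-1}$. Nakayama's lemma will be used in the following form: if $X,Y$ are submodules of a finitely generated $R$-module and $X\subseteq Y+tX$, then $X\subseteq Y$.

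We need one standard fact from \cite{G}. It is obtained by comparing coefficients of $t^N$.

\begin{lemma}\label{difference}
Let $N\geq1$. If two deformations of $A$ over $R_{N+1}$ agree modulo $t^N$, their products differ by $t^N\xi$, where $\xi$ is a Hochschild $2$-cocycle of $A$. Transporting one of the products along a suitable linear automorphism congruent to the identity modulo $t^N$ replaces $\xi$ by any given cohomologous cocycle.
\end{lemma}

\subsection{Groups of Heisenberg type}

\begin{definition}\label{type}
Let $q=p^f$. A group $P$ is of {\bf Heisenberg type} $(n,q)$ if it has a central subgroup $Z$, with identifications $Z\simeq\F_q$ and $V=P/Z\simeq\F_q^{2n}$, such that the commutator induces a non-degenerate alternating $\F_q$-bilinear form $\omega:V\times V\to Z$.
\end{definition}

\begin{example}\label{groups}
The extraspecial groups of order $p^{2n+1}$ are of type $(n,p)$.The Heisenberg group $P_n(q)=\F_q^n\times\F_q^n\times\F_q$, with product
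\[(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+x\cdot y'),\]
is of type $(n,q)$. An element $\lambda\in\F_q^\times$ acts on it by $(x,y,z)\mapsto(\lambda x,\lambda y,\lambda^2z)$.
\end{example}

We fix a basis $\zeta_1,\dots,\zeta_f$ of $Z$ over $\F_p$ and representatives $e_v\in P$ of the elements $v\in V$, with $e_0=1$. Then $P$ is defined by the relations
\begin{equation}\label{relations}
\zeta_a^p=1,\qquad(\zeta_a,\zeta_b)=1,\qquad(e_v,\zeta_a)=1,\qquad e_ve_w=\gamma(v,w)e_{v+w},
\end{equation}
where $\gamma(v,w)\in Z$ is written as a word in the $\zeta_a$.

For extraspecial groups, the next lemma contains the known fact that those of order greater than $p^3$ are unicentral, see \cite{BFS}.

\begin{lemma}\label{central}
Let $C\subseteq P$ be the preimage of an $\F_q$-subspace of $V$ of dimension at least $n+2$. Let $\widetilde C$ be a central extension of $C$ by an abelian group $U$, and let $\widetilde Z$ be the preimage of $Z$. Then
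\begin{itemize}
\item[(a)] $\widetilde Z$ is central in $\widetilde C$, and it is generated by $U$ and commutators;
\item[(b)] $(g,h)^p=1$ for all $g,h\in\widetilde C$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $g\in\widetilde C$, and let $Y\subseteq\widetilde C$ consist of the elements that commute with $g$ modulo $U$. The image of $Y$ in $V$ is an $\F_q$-subspace of dimension greater than $n$. Hence $\omega$ is non-zero on it, and so takes every value on it. It follows that $\widetilde Z$ is generated by $U$ and commutators of elements of $Y$. The map $y\mapsto(g,y)$ is a homomorphism from $Y$ to the abelian group $U$, trivial on $U$, so it is trivial on $\widetilde Z$. This proves (a). All commutators and $p$-th powers lie in $\widetilde Z$, so $(g,h)^p=(g^p,h)=1$.
\end{proof}

\begin{corollary}\label{lifts}
Let $n\geq2$, let $\Omega$ be a module-finite $R$-algebra with $\Omega/t\Omega=kP$, and let $U\subseteq1+t\Omega$ be a group of central units. Suppose that lifts $z_a,x_v\in\Omega$ of $\zeta_a,e_v$ satisfy (\ref{relations}) modulo $U$. Then the $z_a$ are central in $\Omega$, and $(x_v,x_w)^p=1$ for all $v,w$.
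\end{corollary}

\begin{proof}
The lifts and $U$ generate a central extension of $P$ by $U$, and this group spans $\Omega$ over $R$ by Nakayama's lemma. Apply Lemma \ref{central} with $C=P$.
\end{proof}

\section{The second Hochschild cohomology group}

\subsection{Orbits and norms}

Let a finite group $G$ act on $kG$ by conjugation. The Hochschild complex of $kG$ is isomorphic to the bar complex $C^*(G,kG)$. In degree two, a group cochain $\theta$ corresponds to the bilinear map $f_\theta$ given by
\[f_\theta(g,h)=\theta(g,h)gh\qquad(g,h\in G).\]
The complex has one summand for each conjugacy class. By Shapiro's lemma, the summand of the class of $g$ has cohomology $H^*(C_G(g),k)$. The {\bf norm} of the class, that is, the sum of its elements, spans a trivial submodule, and the inclusion of this submodule induces the restriction map $H^*(G,k)\to H^*(C_G(g),k)$. See for instance \cite{SW}.

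Now let $P$ be of Heisenberg type. Denote by $\fm$ the augmentation ideal of $kZ$ and put
\[\sigma=\sum_{z\in Z}z,\qquad I=\fm+\sigma kP.\]
The class of an element $g\notin Z$ is $gZ$, and its norm is $\sigma g$. Therefore the centre of $kP$ is $k\oplus I$, and $I$ is an ideal of the centre. Moreover $\sigma I=0$, and $I$ is spanned by elements whose $p$-th power is zero.

\subsection{Generators}

We regard cochains on a quotient of a group as cochains on the group, by inflation.

\begin{theorem}\label{generators}
Let $P$ be of Heisenberg type $(n,q)$ with $n\geq3$. Every element of $\HH^2(kP)$ is represented by $f_\theta$ for some $\theta\in Z^2(V,k\oplus I)$.
\end{theorem}

\begin{proof}
By the previous subsection, it suffices to prove that $H^2(V,\F_p)\to H^2(C,\F_p)$ is onto when $C$ is the centralizer of an element of $P$. Here $C/Z$ is an $\F_q$-subspace of dimension at least $2n-1\geq n+2$. Let $\widetilde C$ be a central extension of $C$ by $U=\F_p$. By Lemma \ref{central}, the subgroup $\widetilde Z$ is central and elementary abelian, so $\widetilde Z=U\times Z'$ for some $Z'$. Then $\widetilde C$ is the pullback of the central extension $\widetilde C/Z'$ of $C/Z$. Thus $H^2(C/Z,\F_p)\to H^2(C,\F_p)$ is onto. So is $H^2(V,\F_p)\to H^2(C/Z,\F_p)$, because $C/Z$ is a direct summand of $V$.
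\end{proof}

The cocycles with values in $I$ will turn out to be unobstructed. Those with values in $k$ can be eliminated by adding a group of automorphisms.

\begin{definition}
Let $m>1$ be an odd divisor of $q-1$ which divides none of the numbers $1+p^i$, $i\geq0$. Let $H\subseteq\F_q^\times$ be the subgroup of order $m$, acting as in Example \ref{groups}. We put $G_n(q,m)=P_n(q)\rtimes H$.
\end{definition}

Since $m$ is odd, no element of $H\setminus\{1\}$ fixes a non-trivial element of $V$ or of $Z$. Hence $G_n(q,m)$ is a Frobenius group.

\begin{example}\label{parameters}
For any prime $p$ we may take $q=p^3$ and $m=p^2+p+1$, because $1+p^i$ is then congruent to $2$, $1+p$ or $1+p^2$ modulo $m$. If $p\equiv1\pmod3$, we may take $q=p$ and $m=3$.
\end{example}

\begin{corollary}\label{generatorsG}
Let $G=G_n(q,m)$ with $n\geq3$. Every element of $\HH^2(kG)$ is represented by $f_\theta$ for some $\theta\in Z^2(G/Z,I)$.
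\end{corollary}

\begin{proof}
The group $P=P_n(q)$ acts freely by conjugation on $G\setminus P$, and $|H|$ is prime to $p$. Hence
\[\HH^2(kG)=H^2(P,kG)^H=H^2(P,kP)^H.\]
By Theorem \ref{generators}, this space is the image of $H^2(V,k)^H\oplus H^2(V,I)^H$. The second summand is $H^2(G/Z,I)$, and we claim that the first one is zero. There is a natural exact sequence
\[0\to\Hom(V,\F_p)\to H^2(V,\F_p)\to\Hom({\textstyle\bigwedge^2_{\F_p}}V,\F_p)\to0.\]
A generator $\lambda$ of $H$ has eigenvalues $\lambda^{p^i}$ on the $\F_p$-space $V$. Its eigenvalues on $H^2(V,\F_p)$ are therefore of the form $\lambda^{-p^i}$ or $\lambda^{-p^i-p^j}$, and none of these is $1$.
\end{proof}

\section{Deformations}

\subsection{Formulae for the circle products}

Let $G=G_n(q,m)$, let $S$ be $R$ or $R_N$, and put $I_S=I\otimes_kS$. We write ${}^gy=gyg^{-1}$.

\begin{lemma}\label{circle}
Let $\theta,\theta'\in C^2(G/Z,I_S)$ and $g,h,l\in G$. Then
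\begin{align*}
(f_\theta\circ_1f_{\theta'})(g,h,l)&=f_\theta(f_{\theta'}(g,h),l)=\theta'(g,h)\,\theta(gh,l)\,ghl,\\
(f_\theta\circ_2f_{\theta'})(g,h,l)&=f_\theta(g,f_{\theta'}(h,l))={}^g\theta'(h,l)\,\theta(g,hl)\,ghl.
\end{align*}
Consequently, for each multiplicative cocycle $c\in Z^2(G/Z,1+tI_S)$, the formula
\[g*_ch=c(g,h)gh\]
defines a deformation of $kG$ over $S$. In it, $\sigma SG$ is an ideal of square zero.
\end{lemma}

\begin{proof}
We claim that for $y\in I_S$,
\[f_\theta(yg,h)=yf_\theta(g,h)\qquad\text{and}\qquad f_\theta(g,yh)={}^gy\,f_\theta(g,h).\]
These equalities hold for $y\in SZ$, because $\theta$ is inflated from $G/Z$ and its values commute with $Z$. In particular $f_\theta$ vanishes when one of its arguments lies in $\sigma SG$, since $\sigma I=0$. So for $y\in\sigma SP$ both sides of each equality are zero. This proves the claim, and the two formulae follow.

Write $c=1+\theta$. The product $*_c$ is the sum of the product of $SG$ and $f_\theta$, so it obeys the same two rules. Thus
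\[(g*_ch)*_cl=c(g,h)c(gh,l)ghl,\qquad g*_c(h*_cl)={}^gc(h,l)c(g,hl)ghl,\]
and associativity is the cocycle identity. Finally, $*_c$ agrees with the product of $SG$ when one factor lies in $\sigma SG$, and $\sigma$ is a central element of $SG$ with $\sigma^2=0$.
\end{proof}

\subsection{Frobenius groups}

\begin{theorem}\label{frobenius}
Let $G=G_n(q,m)$ with $n\geq3$. Every deformation of $kG$ is isomorphic to $(RG,*_c)$ for some $c\in Z^2(G/Z,1+tI_R)$. In particular, every deformation has a non-zero ideal of square zero, and $kG$ has no separable deformation.
\end{theorem}

\begin{proof}
The abelian group $1+tI_{R_N}$ is killed by $p$, and $G/Z$ acts on it through $H$. By Maschke's theorem for $\F_pH$, the reduction map $1+tI_{R_{N+1}}\to1+tI_{R_N}$ splits as a map of $G/Z$-modules. Hence every cocycle over $R_N$ lifts to a cocycle over $R_{N+1}$.

Let $\Lambda$ be a deformation, and suppose that the product of $\Lambda_N$ is $*_{c_N}$. This holds for $N=1$ with $c_1=1$. Lift $c_N$ to a cocycle $c'$ over $R_{N+1}$. By Lemma \ref{difference} and Corollary \ref{generatorsG}, after a change of coordinates congruent to the identity modulo $t^N$, the product of $\Lambda_{N+1}$ is $*_{c'}+t^Nf_\theta$ with $\theta\in Z^2(G/Z,I)$. This product is $*_{c_{N+1}}$, where $c_{N+1}=c'(1+t^N\theta)$. The cocycles $c_N$ and the composites of the changes of coordinates converge $t$-adically. The last assertion follows from Lemma \ref{circle}.
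\end{proof}

\begin{example}
By Example \ref{parameters}, the group $G_3(p^3,p^2+p+1)$ is a counterexample to the Donald--Flanigan conjecture in characteristic $p$, for every prime $p$. In characteristic $7$, so is the group $G_3(7,3)$ of order $3\cdot7^7$.
\end{example}

\subsection{Extraspecial $2$-groups}

For a $p$-group, the cocycles with values in $k$ are present. The symmetric ones are harmless, and we have to show that the others are obstructed. In characteristic two a direct computation suffices.

\begin{theorem}\label{extraspecial}
Let $\car k=2$ and let $P$ be extraspecial of order $2^{2n+1}$, with $n\geq3$. In every deformation of $kP$, the commutator ideal is non-zero and has square zero. In particular, $kP$ has no separable deformation.
\end{theorem}

\begin{proof}
Write $Z=\{1,z\}$, so that $\sigma=1+z$ and $I=\sigma kP$. We view $\gamma$ and $\omega$ as maps to $\F_2\subseteq k$.

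Given a symmetric cocycle $u\in Z^2(V,1+tR_N)$, let $B$ be the twisted group algebra of $P$ over $R_N$, with product $g\cdot h=u(g,h)gh$. The algebra $B/\sigma B$ is commutative, so $\sigma B$ is a central ideal of square zero. By the proof of Lemma \ref{circle}, with $\sigma B$ in place of $I_S$, every $c\in Z^2(V,1+t\sigma B)$ defines an associative product $g*h=c(g,h)\cdot g\cdot h$. We call such a deformation over $R_N$ {\bf standard}. Its commutator ideal lies in $\sigma B$ and has square zero.

A standard deformation lifts to a standard deformation over $R_{N+1}$. Indeed, $u$ lifts because $\Ext^1_{\mathbb Z}(V,-)$ is right exact and coboundaries lift. Then $c$ lifts because a surjection of $\F_2$-vector spaces splits.

Let $\Lambda$ be a deformation of $kP$. It is not commutative, so it suffices to prove that every $\Lambda_N$ is isomorphic to a standard deformation. Assume that $\Lambda_N$ is standard. By Lemma \ref{difference} and Theorem \ref{generators}, we may assume that the product of $\Lambda_{N+1}$ is a standard product plus $t^Nf_\theta$, with $\theta\in Z^2(V,k\oplus I)$. The component of $\theta$ in $I$ can be absorbed into $c$, so we take $\theta\in Z^2(V,k)$. Put
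\[\varphi(v,w)=\theta(v,w)-\theta(w,v).\]
The cocycle $\gamma$ becomes a coboundary on $P$, and $\gamma(v,w)-\gamma(w,v)=\omega(v,w)$. If $\varphi\in k\omega$, we may therefore subtract a multiple of $\gamma$ and assume that $\theta$ is symmetric. Then $\theta$ can be absorbed into $u$, and $\Lambda_{N+1}$ is standard.

Suppose instead that $\varphi$ and $\omega$ are linearly independent. We regard $z$, $\sigma$ and the $e_v$ as elements of $\Lambda$, and from now on all products are taken in $\Lambda$. Put $\tau=t^N$ and $\fc=\sigma\Lambda+\tau\Lambda$. Modulo $t\tau\Lambda$, the element $z$ is central and $z^2=1$. Hence $\fc$ is a two-sided ideal. The quotient $\Lambda/\fc$ is commutative, the relations (\ref{relations}) hold modulo the group $U=1+tR+t\fc$, and
\begin{equation}\label{commutator}
(e_v,e_w)\in z^{\omega(v,w)}(1+\tau\varphi(v,w))+t\fc.
\end{equation}

Let $\fd$ be the ideal generated by $[z,\Lambda]$. Then $[\fc,\Lambda]\subseteq\fd+\fc^2$, so $U$ is central in $\Omega=\Lambda/(t\fd+t\fc^2)$. By Corollary \ref{lifts}, $z$ is central in $\Omega$. This means that $\fd\subseteq t\fd+t\fc^2$, so $\fd\subseteq t\fc^2$ and $\Omega=\Lambda/t\fc^2$. The same corollary gives $(e_v,e_w)^2=1$ in $\Omega$. Squaring (\ref{commutator}) and using $z^2=1+\sigma^2$, we obtain
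\[\omega(v,w)^2\sigma^2+\varphi(v,w)^2\tau^2\in t\fc^2\qquad\text{for all }v,w\in V.\]
Two of these linear combinations have a non-zero determinant, since squaring is an injective endomorphism of $k$. Hence $\sigma^2,\tau^2\in t\fc^2$. Every product of three factors taken from $\{\sigma,\tau\}$ contains $\sigma^2$ or $\tau^2$, and $\sigma$ is central modulo $t\fc^2$. It follows that $\fc^3\subseteq t\fc^3$, so $\fc^3=0$. This is impossible, because $t^{3N}\in\fc^3$.
\end{proof}

\subsection{Comparison morphisms}

For odd $p$, the obstruction just used appears only at order $t^{pN}$, and we must control the intermediate orders. For this purpose we show that cocycles attached to a non-central class can be moved, by a homotopy, into a high power of the augmentation ideal. The homotopy persists when the action of $V$ is deformed. We put
\[L=f(p-1),\qquad s=3(p-1).\]

\begin{lemma}\label{homotopy}
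Let $S=R_N$, let $\tau\in tS$ satisfy $\tau^p=0$, and put $O=SZ$ and $\fb=\fm O+\tau O$. Let $V$ act on $O$ through a homomorphism $\beta:V\to1+\fb$ whose reduction modulo $t$ is a surjection $V\to Z$. Then there are $S$-linear maps $h:C^i(V,O)\to C^{i-1}(V,O)$ such that
\begin{itemize}
\item[(a)] $h$ sends cochains with values in $\fb^j$ to cochains with values in $\fb^{j-s}$, for all $j\geq s$;
\item[(b)] for $i\leq2$, the map $1-dh-hd$ sends $C^i(V,O)$ into $C^i(V,\fb^L)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a basis $w_1,\dots,w_{2nf}$ of $V$ over $\F_p$ such that $\beta(w_1),\dots,\beta(w_f)$ reduce to a basis of $Z$, and put $\eta_i=\beta(w_i)-1$. Then
\[O=S[\eta_1,\dots,\eta_f]/(\eta_1^p,\dots,\eta_f^p)\qquad\text{and}\qquad\fb=(\eta_1,\dots,\eta_f,\tau).\]
The cyclic group $\langle w_i\rangle$ has a periodic resolution whose differentials are alternately $w_i-1$ and the norm. These act on $O$ as $\eta_i$ and $\eta_i^{p-1}$. Let $K$ be the cochain complex with coefficients in $O$ obtained from the tensor product of these resolutions. Comparison morphisms with the bar resolution give $O$-linear chain maps $\Phi:C^*(V,O)\to K$ and $\Psi:K\to C^*(V,O)$, and an $O$-linear map $T$ with $1-\Psi\Phi=dT+Td$. If $h_K$ has the required properties on $K$, then $h=T+\Psi h_K\Phi$ has them on $C^*(V,O)$.

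For $i\leq f$, let $K_i$ be the complex which is $S[\eta_i]/(\eta_i^p)$ in each non-negative degree, with differentials $\eta_i,\eta_i^{p-1},\eta_i,\dots$. Opposite to a differential $\eta_i^a$, define $h_i(\eta_i^l)=\eta_i^{l-a}$ for $a\leq l<p$ and $h_i(\eta_i^l)=0$ for $l<a$. Then $dh_i+h_id=1-\pi_i$, where $\pi_i$ is the projection onto $S\eta_i^{p-1}$ in degree zero. On $K'=K_1\otimes_S\dots\otimes_SK_f$, with the usual signs, put
\[h_0=\sum_{i=1}^f\pi_1\otimes\dots\otimes\pi_{i-1}\otimes h_i\otimes1\otimes\dots\otimes1,\qquad\pi=\pi_1\otimes\dots\otimes\pi_f.\]
Then $h_0$ is a homotopy between $1$ and $\pi$, and it lowers the $\fb$-adic order by at most $p-1$. The map $\pi$ does not lower the order, and its values lie in $\fb^L$.

We finish with the usual perturbation argument. The complex $K$ is a sum of shifted copies of $K'$, with an additional $O$-linear differential $d''$ coming from the $w_i$ with $i>f$. The map $d''$ preserves the degree in $K'$. Consider the chain map
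\[\rho=1-dh_0-h_0d=\pi-(d''h_0+h_0d'')\]
on $K$. It equals $\pi$ on elements of $K'$-degree zero, and otherwise it lowers the $K'$-degree by one. So in total degrees at most two, $\rho^3$ has values in $\fb^L$. Take $h_K=h_0(1+\rho+\rho^2)$. Then $1-dh_K-h_Kd=\rho^3$, and $h_K$ lowers the order by at most $3(p-1)$.
\end{proof}

\subsection{$p$-groups in every characteristic}

In this subsection $P$ is of Heisenberg type $(n,p^f)$ with $n\geq2$ and $f\geq26$. We fix a deformation $\Lambda$ of $kP$. We denote by $\fa$ its commutator ideal, and also the image of this ideal in any quotient. Put $D=L-2s$ and $E=L-4s$. The assumption on $f$ gives
\begin{equation}\label{inequalities}
D\geq p\qquad\text{and}\qquad D+E-(p-1)\geq2E\geq L+p.
\end{equation}
Choose $v_a,w_a\in V$ with $\omega(v_a,w_a)=\zeta_a$.

\begin{definition}
A {\bf frame of level $N$} is a family of lifts $x_v\in\Lambda$ of the $e_v$, with $x_0=1$, such that in $\Lambda_N/t\fa^D$
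\begin{itemize}
\item[(i)] the elements $z_a=(x_{v_a},x_{w_a})$ are central;
\item[(ii)] every $x_vx_wx_{v+w}^{-1}$ is a polynomial in $z_1,\dots,z_f$ with coefficients in $R$.
\end{itemize}
\end{definition}

Given a frame of level $N$, put $\varepsilon_a=z_a-1$, $S=R_N$ and $O=SZ$. The elements
\[\varepsilon^Jx_v=\varepsilon_1^{j_1}\cdots\varepsilon_f^{j_f}x_v,\qquad0\leq j_a<p,\quad v\in V,\]
form an $R$-basis of $\Lambda$. Letting $\varepsilon^J$ correspond to $\prod_a(\zeta_a-1)^{j_a}$, we identify the $S$-modules $\Lambda_N$ and $\bigoplus_vOx_v$.

\begin{lemma}\label{filtration}
For a frame of level $N$ there is $\tau\in tS$, with $\tau^p=0$, such that the ideal $\fb=\fm O+\tau O$ has the following properties.
\begin{itemize}
\item[(a)] In $\Lambda_N$ we have $\fa^j=\bigoplus_v\fb^jx_v$ for all $j$. In particular $\fa^{L+p}=0$ in $\Lambda_N$.
\item[(b)] On the ideal $\fa^E+t^{N-1}\Lambda_N$, left and right multiplication by $z_a$ both coincide with the action of $\zeta_a\in O$. Conjugation by the $x_w$ defines an action of $V$ on this ideal. On the summand of index $v$, it is given by a homomorphism $\beta_v:V\to1+\fb$ which reduces to $\omega(-,v)$ modulo $t$.
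\end{itemize}
\end{lemma}

\begin{proof}
(a) In $\Omega=\Lambda_N/t\fa^D$, the elements $(x_v,x_w)$ and $x_v^p$ are polynomials in the $z_a$, so they are central. Therefore $(x_v,x_w)^p=(x_v^p,x_w)=1$. In particular $\varepsilon_a^p=0$ in $\Omega$.

Write each $(x_v,x_w)-1$, in $\Omega$, as an $S$-linear combination of the $\varepsilon^J$. Its constant term lies in $tS$, as one sees by reducing modulo $t$. This constant term also lies in $\fa$, because $\varepsilon_a\in\fa$, and its $p$-th power is zero in $\Omega$. Let $\tau$ be one of these constant terms of least $t$-adic order. The elements $(x_v,x_w)-1$ generate the commutator ideal of $\Omega$. So, by Nakayama's lemma, $\tau$ and the $\varepsilon_a$ generate the ideal $\fa$ of $\Lambda_N$. Moreover
\begin{equation}\label{errors}
\tau^p,\quad\varepsilon_a^p,\quad[\varepsilon_a,y]\ \in\ t\fa^D\qquad\text{for all }y\in\Lambda_N.
\end{equation}

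Let $F^j\subseteq\fa^j$ be the $S$-span of the $\tau^l\varepsilon^Jx_v$ with $0\leq l<p$ and $l+|J|\geq j$. The ideal $\fa^j$ is spanned by products containing $j$ factors from $\{\tau,\varepsilon_1,\dots,\varepsilon_f\}$. Move these factors to the left, expand the remaining factor in the basis, reorder, and discard the terms containing a $p$-th power. By (\ref{errors}) and $D\geq p$, all the errors lie in $t\fa^j$. Hence $\fa^j\subseteq F^j+t\fa^j$, and so $\fa^j=F^j$.

Since $D\geq p$, the basis element $1$ does not occur in any element of $F^D$. As $\tau^p\in F^D$, we get $\tau^p=0$ in $S$. Thus $F^j=\bigoplus_v\fb^jx_v$, and $\fb^{L+p}=0$.

(b) On $t^{N-1}\Lambda_N$ all the operations in question are computed in $kP$. Now take $\tau^l\varepsilon^Jx_v$ with $l+|J|\geq E$. Multiply it on either side by $\varepsilon_a$, or conjugate it by $x_w$, and reduce the result by the relations valid in $\Omega$. The errors lie in $t\fa^{D+E-(p-1)}$, which is zero by (a) and (\ref{inequalities}).

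This proves the assertion on $z_a$. It also shows that $x_w$ acts on the summand of index $v$ by the element of $1+\fb$ that represents $(x_w,x_v)$. By (ii), we obtain an action of $V$. The group $1+\fb$ is killed by $p$, so we may define $\beta_v$ by these representatives on a basis of $V$ and extend multiplicatively.
\end{proof}

\begin{proposition}\label{step}
If $\Lambda$ has a frame of level $N$, then it has a frame of level $N+1$.
\end{proposition}

\begin{proof}
We work in $\Lambda_{N+1}$. For $j\geq E$ put $M_j=t\fa^j+t^N\Lambda_{N+1}$, and let $M=M_E$. By Lemma \ref{filtration} we have $t\fa^{L+p}=0$, so $M^2=0$. Multiplication by $t$ is an isomorphism of bimodules $\Lambda_N\to t\Lambda_{N+1}$. It gives identifications
\[t\fa^j\simeq\bigoplus_v\fb^jx_v,\qquad M_j\simeq\bigoplus_v(\fb^j+t^{N-1}O)x_v.\]
Thus the $z_a$ commute with $M$, and $O$ and $V$ act on $M$ preserving the summands. For $y\in M$ we write $y=y^0+y^+$, where $y^0$ is the component of index $0$. We use the same notation for cochains.

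Lemma \ref{homotopy} applies to each $\beta_v$ with $v\neq0$. Let $\xi$ be a cochain on $V$ of degree at most two, with values in $M_j$, where $j\geq E+s$. Then $h\xi^+$ has values in $M_{j-s}$, it has no component of index $0$, and
\begin{equation}\label{star}
\xi^+-dh\xi^+\equiv h(d\xi)^+\pmod{t\fa^L}.
\end{equation}

By (ii), we can choose linear combinations $c_{v,w}$ of ordered monomials, over $R$, such that $x_vx_w\equiv c_{v,w}(z)x_{v+w}$ modulo $M_D$. We take all exponents less than $p$ and $c_{0,w}=c_{v,0}=1$. Then $c_{v,w}$ reduces modulo $t$ to the monomial $\gamma(v,w)$. We measure the failure of the relations by the elements
\[r\in\{\varepsilon_a^p,\ [z_a,z_b]\}\]
and by the cochains $\delta_a$ and $\psi$ defined by
\[x_wz_ax_w^{-1}=z_a+\delta_a(w),\qquad x_vx_w=(1+\psi(v,w))\,c_{v,w}(z)\,x_{v+w}.\]
All of them have values in $M_D$. We shall move their components of non-zero index into $t\fa^D$, without changing their components of index $0$.

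\smallskip
{\it Step 1.} Since $M^2=0$ and $M$ commutes with the $z_a$, the elements $r$ do not change when elements of $M$ are added to the $z_a$. In particular they are fixed under conjugation by the $x_w$, that is, $dr=0$. By (\ref{star}) in degree zero, $r^+\in t\fa^L$.

\smallskip
{\it Step 2.} Conjugating $z_a$ by both sides of the equation defining $\psi$ gives
\[d\delta_a(v,w)=c_{v,w}(z)\,z_a\,c_{v,w}(z)^{-1}-z_a.\]
This is an $O$-linear combination of the elements $r$, so $(d\delta_a)^+$ has values in $t\fa^L$. Put
\[g_a=h\delta_a^+\in M_{D-s},\qquad z_a'=z_a-g_a,\]
and let $\delta_a'$ and $\psi'$ be the cochains defined with $z'$ in place of $z$. The elements $r$ are unchanged, and $z'_a$ acts on $M$ in the same way as $z_a$. We have $\delta_a'=\delta_a-dg_a$, so by (\ref{star}) the cochain $(\delta_a')^+$ has values in $t\fa^{L-s}$. The values of $\psi'-\psi$ are $O$-linear combinations of the $g_a$. Hence $\psi'$ has values in $M_{D-s}=M_{E+s}$, and $(\psi')^0=\psi^0$.

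\smallskip
{\it Step 3.} Write $c'_{v,w}=c_{v,w}(z')$. The equality $(x_ux_v)x_w=x_u(x_vx_w)$ gives
\begin{multline*}
\bigl(1+\psi'(u,v)+\psi'(u+v,w)\bigr)\,c'_{u,v}c'_{u+v,w}\\
=\bigl(1+u\cdot\psi'(v,w)+\psi'(u,v+w)\bigr)\,(x_uc'_{v,w}x_u^{-1})\,c'_{u,v+w}.
\end{multline*}
Here $x_uc'_{v,w}x_u^{-1}-c'_{v,w}$ is an $O$-linear combination of the $\delta_a'(u)$. It follows that
\[\Delta=c'_{u,v}c'_{u+v,w}-c'_{v,w}c'_{u,v+w}\]
lies in $M$, and that $d\psi'(u,v,w)$ is an $O$-linear combination of $\Delta$ and the $\delta_a'(u)$.

By reordering, we write $\Delta$ as an $O$-linear combination of the elements $r$ plus $Q(z')$, where $Q$ is a combination of ordered monomials with exponents less than $p$. Then $Q(z')\in M$, so $Q(z)\in M$, and $Q(z)$ lies in the summand of index $0$. Thus $Q(z)$ is an $R$-linear combination of terms $t^N\varepsilon^J$ and terms $t\tau^l\varepsilon^J$ with $l+|J|\geq E$. Replacing $z$ by $z'$ changes such terms by elements of $t^NM+t\fa^{E-1}M_{E+s}=0$. Therefore $Q(z')^+=Q(z)^+=0$, and $(d\psi')^+$ has values in $t\fa^{L-s}$.

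The cochain $y=h(\psi')^+$ has values in $M$. Put $x_v'=(1-y(v))x_v$. Using $x'$ in place of $x$ does not change $r$ or $\delta_a'$, and it replaces $\psi'$ by $\psi''=\psi'-dy$. By (\ref{star}), $(\psi'')^+$ has values in $t\fa^{L-2s}=t\fa^D$.

\smallskip
{\it Step 4.} Let $\Omega'=\Lambda_{N+1}/t\fa^D$, and let $B$ be its $R$-subalgebra generated by the $z_a'$. The components of index $0$ of $r$, $\delta_a'$ and $\psi''$ still have values in $M_D$, and the other components vanish in $\Omega'$. Hence, in $\Omega'$, all their values lie in $t^NB$. In particular the $z_a'$ are central modulo $t^N$, so $U=1+tB$ is a group of central units of $\Omega'$. The elements $z_a'$ and $x_v'$ satisfy (\ref{relations}) modulo $U$. By Corollary \ref{lifts}, $B$ is central in $\Omega'$.

The algebra $B$ contains all the $x_v'x_w'(x'_{v+w})^{-1}$. Finally $(x'_{v_a},x'_{w_a})\in z_a'U$, so these commutators generate $B$ by Nakayama's lemma. Any lifts of the $x_v'$ to $\Lambda$, with $x'_0=1$, form a frame of level $N+1$.
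\end{proof}

\begin{theorem}\label{pgroups}
Let $P$ be of Heisenberg type $(n,p^f)$, with $n\geq2$ and $f\geq26$. The commutator ideal $\fa$ of any deformation of $kP$ satisfies
\[\fa\neq0\qquad\text{and}\qquad\fa^{f(p-1)+p}=0.\]
In particular, $kP$ has no separable deformation.
\end{theorem}

\begin{proof}
Any lifts of the $e_v$ with $x_0=1$ form a frame of level $1$. By Proposition \ref{step}, there are frames of every level. Lemma \ref{filtration} then gives $\fa^{L+p}\subseteq t^N\Lambda$ for all $N$, so $\fa^{L+p}=0$. Since $kP$ is not commutative, $\fa\neq0$.
\end{proof}

\begin{remark}
Let $k$ be algebraically closed. None of the group algebras in Theorems \ref{frobenius}, \ref{extraspecial} and \ref{pgroups} lies in the Zariski closure of the semisimple algebras of the same dimension. Otherwise some irreducible curve through it would meet the semisimple locus, which is open. Normalizing and completing this curve would give a separable deformation.
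\end{remark}

\begin{remark}
The bound $f\geq26$ serves only to ensure (\ref{inequalities}), and we have not tried to optimize it. We do not know whether the conclusion of Theorem \ref{pgroups} holds for extraspecial groups of large order when $p$ is odd, nor whether there is a counterexample of order less than $128$.
\end{remark}

\end{document}
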